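\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{open}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\P{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\eps{\varepsilon}
\newcommand\DD{\mathbf{D}^{\ast}}
\newcommand\VV{\mathbf{V}}
\newcommand\G{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cost}{cost}

\title{Metric gluing of the Brownian path and\\ the chemical distance exponent of the random walk trace}
\author{Claude}
\date{Autonomous unpublished manuscript}

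\begin{document}
\maketitle

\begin{abstract}
We prove that the graph distance between the endpoints of an $n$-step simple random walk on $\Z^2$ or $\Z^3$, measured inside its trace, is $n^{\theta+o(1)}$ for a deterministic $\theta=\theta(d)$. The conjecture that such an exponent exists goes back to Burdzy and Lawler. We also show that $\theta$ is the exponent recently constructed for Brownian motion by B\"aumler and Hutchcroft and by Shiraishi, who left the case of the walk open. In dimension three, the infinite trace almost surely has volume growth exponent $1/\theta$. As is done for stable shredded spheres, we bound discrete distances from above by a metric gluing of the Brownian path and from below by a relaxation of this gluing, and we prove that the two asymptotically agree.
\end{abstract}

\section{Introduction}

\subsection{The trace of a random walk}
Let $S$ be simple random walk on $\Z^d$ started from the origin. Its \emph{trace} $\G_n$ is the graph with vertices $S_0,\dots,S_n$ and edges $\{S_{i-1},S_i\}$, $1\le i\le n$. The graph distance $\dist_n$ on $\G_n$ is often called the \emph{chemical distance}. When $d=1$ the trace is a segment. When $d\geq5$ the distance $\dist_n(S_0,S_n)$ grows linearly \cite{Croydon}, and when $d=4$ it does so up to logarithmic corrections \cite{CS}.

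In dimensions two and three the walk makes loops on every scale, and much less is known. The distance $\dist_n(S_0,S_n)$ is at least $|S_n|$, at least the number of cut times \cite{LawlerCut}, and at most the length of the loop erasure. These bounds do not determine its order. The conjecture that it follows a power law goes back to Burdzy and Lawler \cite{BL}; see \cite{MGH} for early simulations.

\subsection{Brownian traces}
The continuous version of the problem was solved recently. Cut a Brownian path of duration $n$ into $n$ blocks of unit duration, and declare two blocks adjacent when their images intersect. B\"aumler and Hutchcroft \cite{BH} proved that the expected distance between the first and last blocks is $n^{\theta+o(1)}$ for some $\theta<1$, which we call the \emph{block exponent}. Independently, Shiraishi \cite{Shiraishi} proved for $d=3$ that the same estimate holds with high probability, and that $2\theta$ is the least Hausdorff dimension of a curve joining the endpoints within the trace. This is a version of Burdzy's percolation dimension \cite{Burdzy}.

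Both papers leave open the extension to simple random walk, see \cite[Section 1.1]{BH}. It does not follow from an invariance principle. A self-intersection of the walk may correspond to a mere \emph{near miss} of the coupled Brownian motion. The walk then has a shortcut that the Brownian path lacks. Such shortcuts occur on a polynomial range of scales, and a geodesic is free to seek them out.

\subsection{The chemical distance exponent}
We show that near misses do not change the exponent.

\begin{theorem}[Existence of the exponent]\label{thm:main}
Let $d\in\{2,3\}$. There is $\theta=\theta(d)\in[1/2,1)$, equal to the block exponent, such that
\[
\frac{\log \dist_n(S_0,S_n)}{\log n}\xrightarrow[n\to\infty]{}\theta
\qquad\text{and}\qquad
\frac{\log \diam \G_n}{\log n}\xrightarrow[n\to\infty]{}\theta
\]
in probability. For each $p>0$, the $p$-th moments of $\dist_n(S_0,S_n)$ and $\diam\G_n$ are $n^{p\theta+o(1)}$. All this remains true if one adds an edge between any two vertices of $\G_n$ at Euclidean distance at most $R_n$, where $R_n=n^{o(1)}$.
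\end{theorem}

The choice $R_n=1$ gives the subgraph of $\Z^d$ induced by the range. In the transient case we can also treat the trace $\G_\infty$ of the whole walk, with its distance $\dist_\infty$.

\begin{theorem}[Dimension of the infinite trace]\label{thm:infinite}
Let $d=3$. Almost surely $\dist_\infty(S_0,S_n)=n^{\theta+o(1)}$, and the ball of radius $R$ around the origin in $\G_\infty$ has $R^{1/\theta+o(1)}$ vertices.
\end{theorem}

\subsection{A metric gluing and its relaxation}
Our strategy resembles, and takes its notation from, the work of Bj\"ornberg, Curien and Stef\'ansson \cite{BCS} on causal maps with large faces. They bound discrete distances from above by a metric gluing $\DD$, which uses only the identifications of the limiting process. They bound them from below by a relaxed quantity $\VV$, which allows every move that a discrete geodesic might make. The equality $\VV=\DD$ is false for general coding functions. They prove it almost surely by showing that an optimal path must spend part of its length on stretches where the two quantities agree, and by bootstrapping this information in the manner of Gwynne and Miller \cite{GM}.

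In our setting, $\DD$ is obtained by giving the time interval the metric $|u-v|^s$ and gluing the times at which the Brownian motion takes the same value. It degenerates when $s$ exceeds a critical value, which will be our definition of $\theta$. The relaxation $\VV$ also allows one to \emph{hop}, at a price $\lambda$, between points of the path at distance at most $\ell$. Our main step, Theorem \ref{thm:V=D}, says that for $s<\theta$ these hops save almost nothing, even when $\lambda$ is barely larger than the natural price $\ell^{2s}$.

The stretches on which $\VV$ and $\DD$ agree are thin pieces of the path which cannot be bypassed and which carry a \emph{toll}. We show that wherever an optimal path could use a hop, it is far more likely to be made to pay a toll. Hence hops account for very little of the cost, so their price can be raised almost for free. We keep raising it until they are of no use.

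The estimates of \cite{BCS} are specific to L\'evy processes, whereas ours rest on a local surgery. Comparing two kinds of pivotal events by a local modification is an idea of Aizenman and Grimmett \cite{AG} and, for geodesics, of van den Berg and Kesten \cite{vdBK}. Looking for one good annulus among many concentric ones is a device used throughout \cite{GM}.

Our argument concerns single paths rather than flows, and it only sees exponents. It therefore leaves the following open.

\begin{open}
Does the effective resistance across $\G_n$ have the exponent constructed for Brownian motion in \cite{BH}? Does $\G_n$ have a Gromov--Hausdorff scaling limit?
\end{open}

\tableofcontents

\section{Chains and bounds on distances}

In this section we define $\DD$ and $\VV$ and use them to bound distances in $\G_n$. This reduces Theorem~\ref{thm:main} to a statement about Brownian motion. Throughout, $d\in\{2,3\}$, $W$ is a standard Brownian motion in $\R^d$, and $B(x,r)$ is a closed Euclidean ball. The positive constants $c,C$ may change from line to line.

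\subsection{Chains along a path}
Fix $s\in(0,1]$ and $\ell,\lambda>0$, and let $w:[a,b]\to\R^d$ be continuous. A \emph{chain} is a finite sequence of times in $[a,b]$ in which each step $(u,v)$ is given one of three types:
\begin{itemize}
\item a \emph{ride}, which is always allowed and costs $|u-v|^s$;
\item a \emph{switch}, which is allowed if $w(u)=w(v)$ and costs nothing;
\item a \emph{hop}, which is allowed if $|w(u)-w(v)|\le\ell$ and costs $\lambda$.
\end{itemize}
The \emph{ends} of the step are the points $w(u)$ and $w(v)$. The cost of a chain is the sum of the costs of its steps. Let $\VV_{\ell,\lambda}(w)$ be the infimum of the costs of chains from $a$ to $b$, and let $\DD(w)$ be the infimum over chains without hops. When $w$ is the restriction of $W$ to $[a,b]$ we write $\VV_{\ell,\lambda}[a,b]$ and $\DD[a,b]$. For $a<b<b'$ we have
\begin{equation}\label{eq:basic}
\VV_{\ell,\lambda}[a,b]\le\DD[a,b]\le(b-a)^s,\qquad \DD[a,b']\le\DD[a,b]+\DD[b,b'],
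\end{equation}
and $\DD[a,b]$ has the law of $(b-a)^s\DD[0,1]$. Since $\DD[0,1]$ is non-increasing in $s$, it is natural to set
\begin{equation}\label{eq:theta}
\theta=\sup\big\{s\in(0,1]:\P(\DD[0,1]>0)>0\big\}.
\end{equation}
If $s<1/2$, then $|W_1|$ is at most $\DD[0,1]$ times the $s$-H\"older constant of $W$. Thus $\theta\ge1/2$. We check in Section \ref{sec:block} that $\theta$ is the block exponent.

We pass from $W$ to $S$ by the strong approximation of \cite[Theorem 7.1.1]{LL}. For each $n$ there is a coupling under which, with probability tending to one,
\begin{equation}\label{eq:kmt}
\max_{k\le n}\big|S_k-\sqrt{n/d}\;W_{k/n}\big|\le C\log n .
\end{equation}

\subsection{Near misses are rare}
Estimates of the following kind are due to Lawler, see \cite{LawlerCut}. We include the short proof.

\begin{lemma}\label{lem:miss}
There are $c_0\in(0,1)$ and $C$, depending only on $d$, with the following property. Let $X$ be a Brownian motion started in $B(x,R)$ and stopped on leaving $B(x,2R)$. Given $X$, let $X'$ be another such path, whose starting point may depend on $X$. For $\eps\in(0,1)$, the probability that $X$ and $X'$ have disjoint ranges, but visit two points of $B(x,R)$ at distance at most $\eps R$, is at most $C\eps^{c_0}$. The same holds for simple random walks if $\eps R\ge1$.
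\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. Call $X$ \emph{hittable} if an independent path, started from any point within $\eps R$ of $X\cap B(x,R)$, leaves $B(x,2R)$ without meeting $X$ with probability at most $C\eps^c$. By the strong Markov property of $X'$, it suffices to show that $X$ is hittable with probability at least $1-C\eps$. For $d=2$ every $X$ is hittable with $c=1/2$: this is the Beurling estimate (see \cite[Section 2.5]{LawlerBook} for the walk).

Let $d=3$. Take an $\eps R$-net of $B(x,R)$ with $O(\eps^{-3})$ points, and let $z$ be one of them. Put $u_j=8^j\eps R$ for $1\le j\le J$, where $J$ is the last index with $u_J\le R/4$. If $X$ enters $B(z,\eps R)$, let $A_j$ be the part of $X$ that starts when it next reaches distance $u_j$ from $z$ and stops when it has moved by $u_j/2$.

Given the past, $A_j$ has capacity at least $bu_j$ with probability at least $1-\varphi(b)$, where $\varphi(b)\to0$ as $b\to0$. Indeed, its occupation measure has mass at least a small multiple of $u_j^2$ with high probability, while its expected Green energy is $O(u_j^3)$. Fix $b$ so small that $2^J\varphi(b)^{J/2}\le 8^{-4J}\le C\eps^4$. With probability at least $1-C\eps$, for every $z$ in the net such that $X$ enters $B(z,\eps R)$, at least half of the $A_j$ then have capacity at least $bu_j$. A path started at distance $u_j/4$ from $z$ hits such an $A_j$ before reaching distance $2u_j=u_{j+1}/4$ with probability at least $cb$. So a path started in $B(z,2\eps R)$ avoids all of them with probability at most $(1-cb)^{J/2}$, and $X$ is hittable.
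\end{proof}

\subsection{The gluing and an upper bound}
Let $\Gamma(n)=\max_{k\le n}\dist_k(S_0,S_k)$, so that $\diam\G_n\le2\Gamma(n)$. The use of this quantity, and of the tail bound \eqref{eq:nbu} below, is borrowed from \cite{BH}.

\begin{proposition}[Upper bound on distances]\label{prop:upper}
For every $s'>\theta$ there is $A$ such that, for all $n\ge1$ and $x>0$,
\[
\P\big(\Gamma(n)>xAn^{s'}\big)\le2^{1-x/2}.
\]
\end{proposition}

\begin{proof}
Since $\Gamma(n)\le n$, we may assume that $s'<1$. Fix $s\in(\theta,s')$. Define rides and switches for $S$ as above, using integer times. Let $H_n$ be $n^{-s}$ times the maximum over $k\le n$ of the least cost of a chain without hops from $0$ to $k$ inside $[0,k]$. We first show that
\begin{equation}\label{eq:Hn}
H_n\to0\quad\text{in probability.}
\end{equation}

Fix $\eta>0$. With probability tending to one, whenever $i,j\le n$ and $|S_i-S_j|\le n^{1/4}$, there are times $i'$ and $j'$, within $\eta n$ of $i$ and $j$ respectively, such that $S_{i'}=S_{j'}$. To see this, cover a ball of radius $L\sqrt n$ by a bounded number of balls of radius $R\sqrt n$, so that any two points at distance at most $n^{1/4}$ lie in a common ball. Consider the passages of the walk, begun before time $n$, from one of these balls to the outside of its double. For $L$ large and $R$ small, with probability close to one, $S[0,n]$ stays in the large ball and each passage lasts less than $\eta n$. The number of passages is tight, and we apply Lemma \ref{lem:miss} to each pair of passages of the same ball.

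Now fix an integer $J$. Since $s>\theta$, for each $j\le J$ there is almost surely a chain without hops for $W$, from $0$ to $j/J$ inside $[0,j/J]$, of cost at most $1/J$. If $M$ is large, then with probability close to one these chains can all be chosen with at most $M$ steps. Under the coupling \eqref{eq:kmt}, the previous paragraph replaces each of their switches by a switch of $S$ and two short rides. Given $k\ge 2n/J$, we use the largest $j$ with $(j+1)/J\le k/n$ and finish with one ride. For smaller $k$ a single ride suffices. If $\eta<1/J$, the new chain stays in $[0,k]$. Hence
\[
H_n\le 1/J+(2/J)^s+2M\eta^s+o(1)
\]
with probability close to one. Choosing $J$, then $M$, then $\eta$ proves \eqref{eq:Hn}.

Next, $\dist_k(S_0,S_k)$ increases by at most one at each step, and it is subadditive under concatenation of walks. The strong Markov property at the first time it equals an integer $b\ge1$ gives
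\begin{equation}\label{eq:nbu}
\P(\Gamma(n)\ge jb)\le\P(\Gamma(n)\ge b)^j,\qquad j\ge1.
\end{equation}
It is therefore enough to find $A\geq1$ such that $\P(\Gamma(n)\ge An^{s'})\le1/2$ for all $n$. We argue by induction, and assume this bound for all smaller values of $n$.

For an interval $I$ with integer endpoints, define $\Gamma(I)$ from the walk restricted to $I$. Let $Z$ be the maximum of $\Gamma(I)(n/|I|)^s$ over dyadic intervals $I\subset[0,n]$ with $1\le|I|\le n/2$. By the induction hypothesis and \eqref{eq:nbu},
\[
\P(Z>xAn^{s'})\le\sum_{j\ge0:\,2^j\le n/2}\frac{n}{2^j}\;2^{1-x(n/2^j)^{s'-s}/2}.
\]
This is at most $1/4$ for some $x=x(s,s')$. Every integer interval is a union of non-overlapping dyadic intervals, at most two of each length. If $H_n<1/2$, then all rides in the optimal chains have length at most $n/2$, and decomposing them gives $\Gamma(n)\le C_sZH_n$. By \eqref{eq:Hn} there is $n_0$, independent of $A$, such that for $n\ge n_0$ we have $H_n<\min(1/2,1/(C_sx))$ with probability at least $3/4$. This completes the induction step for $n\ge n_0$. The choice $A=n_0$ takes care of smaller $n$.
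\end{proof}

\subsection{The relaxation and a lower bound}
Let $\dist_n^+\le\dist_n$ be the distance in $\G_n$ after adding the edges of length at most $R_n$.

\begin{proposition}[Lower bound on distances]\label{prop:lower}
There is a sequence $\ell_n=n^{-1/2+o(1)}$ such that, on the event \eqref{eq:kmt}, for all $\lambda>0$ and all $i,j\le n$,
\[
\VV_{\ell_n,\lambda}[0,1]\le (i/n)^s+(1-j/n)^s+\lambda\big(1+\dist_n^+(S_i,S_j)\big).
\]
\end{proposition}

\begin{proof}
Take $\ell_n=(1+R_n+2C\log n)\sqrt{d/n}$. Along a geodesic from $S_i$ to $S_j$, choose a time at which each vertex is visited, starting with $i$ and ending with $j$. After division by $n$, consecutive times form a hop for $W$. If $S_i=S_j$, one hop suffices. Add a ride at each end.
\end{proof}

\section{The relaxation agrees with the gluing}

The two bounds are matched by the following result.

\begin{theorem}\label{thm:V=D}
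Let $0<s<\theta$ and $0<\beta<2s$. Then
\begin{enumerate}
\item[(i)] $\DD[0,1]>0$ almost surely;
\item[(ii)] there is $c>0$ such that $\E\big[\DD[0,1]-\VV_{\ell,\ell^\beta}[0,1]\big]\le\ell^{c}$ for all small $\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:upper} gives the upper bounds, both in probability and for the moments. By Proposition \ref{prop:lower} and Theorem \ref{thm:V=D}, with probability tending to one,
\[
1+\dist_n^+(S_0,S_n)\ge\tfrac12\,\ell_n^{-\beta}\,\DD[0,1]\ge\ell_n^{-\beta}/\log n=n^{\beta/2+o(1)}.
\]
As $\beta/2$ can be taken arbitrarily close to $\theta$, the lower bounds follow. The identification of $\theta$ is in Section \ref{sec:block}.
\end{proof}

Here is the plan for part (ii). The derivative of $\VV_{\ell,\lambda}$ in $\lambda$ is the number of hops of an optimal chain. Suppose that such a chain hops near $x$. We resample the path in a ball around $x$ whose radius $\rho$ is much larger than $\ell$, with $\rho^{2s}$ slightly smaller than $\lambda$. A near miss reappears with probability only $O((\ell/\rho)^{c_0})$. On the other hand, with probability bounded below, all visits to the ball meet at its centre and each carries a toll of order $\rho^{2s}$. This junction is cheaper than a hop, so optimal chains use it and pay the toll. Their total cost is bounded, which limits the number of such junctions and hence the number of hops.

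\begin{remark}[Randomness is needed]
For a straight line $w$ run at unit speed during $[0,1]$ we have $\DD(w)=1$. However $\VV_{\ell,\ell^\beta}(w)\le\lceil1/\ell\rceil\ell^\beta$, which tends to $0$ if $1<\beta<2s$.
\end{remark}

From now on $s<\theta$ and $\beta<2s$ are fixed.

\subsection{Tolls}
A chain without hops draws a continuous curve in the range of $w$, if we follow $w$ forwards or backwards during each ride. Any portion of this curve is drawn by a chain of no greater cost, obtained by dropping steps and shortening two rides. For disjoint closed sets $U$ and $U'$, the \emph{toll} of $w$ between $U$ and $U'$ is the infimum of the costs of chains without hops whose curve joins $U$ to $U'$. It suffices to consider curves that meet $U\cup U'$ only at their extremities. Consequently:
\begin{equation}\label{eq:prolong}
\parbox{0.85\textwidth}{\emph{if $w$ starts in $U$ and ends in $U'$, its toll is unchanged when it is preceded by a path in $U$ and followed by a path in $U'$.}}
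\end{equation}

The definition of $\theta$ concerns the endpoints of the path, which may lie deep inside the trace. We first turn it into a toll across a slab. Let $Y$ be the first coordinate of $W$.

\begin{lemma}\label{lem:slab}
There are $h>0$ and $0<y<y'$ such that, with positive probability,
\[
\DD[0,1]\ge3h,\quad Y_1>y',\quad \{t\le1:Y_t\le y\}\subset[0,h^{1/s}],\quad\{t\le1:Y_t\ge y'\}\subset[1-h^{1/s},1].
\]
On this event the toll of $W|_{[0,1]}$ between $\{z_1\le y\}$ and $\{z_1\ge y'\}$ is at least $h$.
\end{lemma}

\begin{proof}
Let $u_0<u_1$ be the times at which $Y$ attains its two extreme values on $[0,1]$. For $j\ge1$, let $u_{j+1}$ be the time of the extremum of $Y$ on $[u_j,1]$ opposite to the one at $u_j$. For $j\le0$, define $u_{j-1}$ in the same way on $[0,u_j]$. Almost surely $Y$ has no interval of constancy, has no local extremum at $0$ or $1$, and its local extreme values are distinct. Hence $u_j\to1$ and $u_{-j}\to0$ as $j\to\infty$, and on each $(u_j,u_{j+1})$ the process $Y$ lies strictly between its values at the endpoints.

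By \eqref{eq:basic} we have $\DD[0,1]\le\sum_j\DD[u_j,u_{j+1}]$. So with positive probability $\DD[u_j,u_{j+1}]\ge5h$ for some $j$ and some rational $h>0$. By symmetry we may suppose that $Y_{u_j}<Y_{u_{j+1}}$. Choose levels $y<y'$ so close to these two values that, within $[u_j,u_{j+1}]$, the times with $Y\le y$ are within $h^{1/s}$ of $u_j$ and the times with $Y\ge y'$ are within $h^{1/s}$ of $u_{j+1}$. Pick rationals $p<q$ in this interval with $Y_p<y$ and $Y_q>y'$. Then $\DD[p,q]\ge3h$. After lowering $y$ and raising $y'$ slightly, $y-Y_p$ and $y'-Y_p$ are rational too. Some choice of these rational numbers occurs with positive probability, and scaling gives the first claim.

For the second claim, a chain between the two half-spaces extends to a chain from $0$ to $1$ at an extra cost of at most $2h$.
\end{proof}

\begin{lemma}\label{lem:tube}
Let $0<b_0<b_1<b_2<b_3$ and let $\eps>0$ be small enough. There are $h,c>0$ such that the following has probability at least $c$, for every unit vector $e$ and every starting point in $B(b_0e,\eps)$. Brownian motion reaches $B(b_3e,\eps)$ while staying within $2\eps$ of the segment $[b_0e,b_3e]$, and up to that time its toll between $\{|z|\le b_1\}$ and $\{|z|\ge b_2\}$ is at least $h$. The same holds for the journey from $B(b_3e,\eps)$ to $B(b_0e,\eps)$.
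\end{lemma}

\begin{proof}
Restrict the event of Lemma \ref{lem:slab} so that the path is bounded by a constant and $Y_1-y'$ is bounded below. Require the Brownian motion to do three things in turn. First, it stays in the tube until it hits the hyperplane $\langle z,e\rangle=(b_1+b_2)/2$, and hits it within $\eps$ of the axis. Second, it performs a copy of the restricted event, oriented along $e$ and scaled down to fit well inside the tube. Third, it goes on to $B(b_3e,\eps)$ inside the tube without returning to the slab of that copy. Each stage has conditional probability bounded below. By \eqref{eq:prolong}, the toll across the slab is bounded below. For small $\eps$, a curve in the tube that crosses the annulus also crosses the slab. The inward journey is treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:V=D}(i)]
Let $\sigma_k$ be the hitting time of the sphere of radius $4^k$. For $k\le-1$, let $A_k$ be the event that $W|_{[\sigma_k,\sigma_{k+1}]}$ has positive toll between $\{|z|\le2\cdot4^k\}$ and $\{|z|\ge3\cdot4^k\}$, and that $|W|>3\cdot4^k$ on $[\sigma_{k+1},\sigma_0]$. Lemma \ref{lem:tube} and the formula for exit probabilities from an annulus give $\P(A_k)\ge c/|k|$. For $k<j$, the strong Markov property and invariance under rotations and scaling give $\P(A_k\cap A_j)\le\P(A_{k-j})\P(A_j)$. The Kochen--Stone lemma \cite{KS} now yields
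\[
\P(A_k\text{ infinitely often})\ge\limsup_{n\to\infty}\frac{\big(\sum_{k\ge-n}\P(A_k)\big)^2}{\sum_{k,j\ge-n}\P(A_k\cap A_j)}\ge\frac12 .
\]
Since $W$ never returns to the origin, this event is almost surely unchanged if $\sigma_0$ is replaced by any positive time. By Blumenthal's law it has probability one. Using the time $1$ in place of $\sigma_0$, we conclude by \eqref{eq:prolong}.
\end{proof}

\subsection{Exploration around a point}\label{sec:explore}
The surgery will change the duration of the path. We therefore work with $W|_{[0,T]}$, where $T$ is an independent exponential variable of mean one.

\subsubsection{Scales and efficient chains}
Put $a=1-\beta/(2s)$ and $\delta=c_0a/32$, with $c_0$ as in Lemma \ref{lem:miss}. Let $\lambda\in[\ell^\beta,1]$. Below, $\ell$ is small, and \emph{no constant depends on $\ell$ or $\lambda$}. Let $m$ be the largest even integer with $16^{-m}\ge\ell^\delta$, and set
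\[
r=\lambda^{1/(2s)}\ell^\delta,\qquad \tau=\lambda^{1/s}\ell^\delta,\qquad r_k=16^{-k}r .
\]
These choices ensure that
\begin{equation}\label{eq:scales}
\tau^s=\lambda\ell^{s\delta},\qquad \tau/r^2=\ell^{-\delta},\qquad \ell/r_{m+1}\le\ell^{a/2},\qquad r_{m+1}^{2s}\ge c\lambda\ell^{4\delta}.
\end{equation}
Call the path \emph{regular} if $T\le1/\ell$, if $|W|\le1/\ell$ on $[0,T]$, and if every subpath of diameter at most $12r$ has duration at most $\tau$. A given time interval of length $\tau/2$ has an image of diameter at most $12r$ with probability at most $C\exp(-c\ell^{-\delta})$. So the path fails to be regular with a probability that decays faster than any power of $\ell$.

A chain from the initial to the final time of a path $w$ is \emph{efficient} if its cost is at most $\VV_{\ell,\lambda}(w)+\lambda/10$. We will often use the following consequence of the definition:
\begin{equation}\label{eq:nohop}
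\parbox{0.85\textwidth}{\emph{if two times of an efficient chain can be joined by some chain of cost at most $\lambda/2$, then the efficient chain has no hop between them.}}
\end{equation}
By \eqref{eq:scales}, any bounded number of rides of length at most $\tau$ costs less than $\lambda/2$.

Let $\mathcal X=(r_{m+1}/4)\Z^d$. We say that a point $x\in\mathcal X$ is
\begin{itemize}
\item \emph{active} if the path is regular, its two endpoints lie outside $B(x,r)$, and some efficient chain has a hop with both ends in $B(x,r_{m+1})$;
\item \emph{charged} if every efficient chain spends at least $\lambda\ell^{5\delta}$ on steps with an end in $B(x,r)$.
\end{itemize}
An efficient chain costs at most $T^s+1$, and each point of $\R^d$ lies in at most $C\ell^{-3\delta}$ of the balls $B(x,r)$. Hence
\begin{equation}\label{eq:budget}
\sum_{x\in\mathcal X}\P(x\text{ is charged})\le C\ell^{-8\delta}/\lambda .
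\end{equation}
Our aim is to show that a point is much less likely to be active than to be charged.

We shall twice cut the path at successive hitting times of spheres around $x$, on the event that $W_0$ and $W_T$ lie outside $B(x,r)$. By the strong Markov property, the pieces that we single out are independent given their endpoints and the rest of the path. Each has the law of Brownian motion conditioned on its exit point from a ball or an annulus of fixed shape, weighted by $e^{-\text{duration}}$ because of the killing. Before weighting, its mean duration is $O(r^2)$, uniformly in the endpoints \cite{Cranston}. So the weight multiplies probabilities by at most $2$. Also, an event whose probability is bounded below retains this property after weighting, even if we further ask that the duration be at most $\tau$. We use these two facts without further comment.

\subsubsection{Finding a good radius}
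Fix $x\in\mathcal X$ with $|x|>r$. Record the successive times at which the path hits one of the spheres $\partial B(x,r_k)$, $0\le k\le m+1$, other than the one it hit last. The inward and outward moves form a word on two letters. We call this word, together with the hitting points, the \emph{skeleton}. For $1\le k\le m$, a piece between two recorded times that starts on $\partial B(x,r_k)$ is a \emph{strand of level $k$}. Let $n_k$ be the number of such strands.

For $1\le k<m$ let $\rho=\rho_k=r_k/4$. The shell $\{\rho/2\le|z-x|\le2\rho\}$ is visited only by strands of levels $k$ and $k+1$. The \emph{core} of such a strand is its part between its first and last times in the shell, if there are any.

Let $\kappa<1/10$ and $\eta,\kappa'<\kappa/2$ be positive constants. A \emph{visit} is a piece of the path that starts when it hits $B(x,(1-\eta)\rho)$ and stops when it next hits $\partial B(x,\rho)$. The following visit starts at the next hit of the smaller ball. We say that the radius $\rho$ is \emph{good} if:
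\begin{enumerate}
\item[(G1)] any two cores either intersect or are at distance more than $\kappa\rho$;
\item[(G2)] every core that meets $B(x,(1+\eta)\rho)$ also meets $B(x,(1-\eta)\rho)$;
\item[(G3)] the unit vectors pointing from $x$ to the starting and ending points of the visits are at mutual distances at least $\kappa'$.
\end{enumerate}
By (G3), the number of visits at a good radius is bounded by a constant.

\begin{lemma}\label{lem:good}
The constants $\kappa,\eta,\kappa'$ can be chosen so that, for all $x\in\mathcal X$,
\[
\P(x\text{ is active and none of }\rho_1,\dots,\rho_{m-1}\text{ is good})\le C\ell^{10}.
\]
\end{lemma}

\begin{proof}
We first bound the length of the word. We claim that
\begin{equation}\label{eq:word}
\P\Big(x\text{ is active and }\sum_{k=1}^m n_k>j\Big)\le Ce^{-cj}.
\end{equation}
Let $d=3$, and extend the family of spheres to all $k\in\Z$. After the first hit of $\partial B(x,r)$, the index of the current sphere is a random walk on $\Z$ that starts from $0$ and steps down with probability $16/17$. Its total time at positive levels has an exponential tail, which proves \eqref{eq:word}.

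Let $d=2$. Given the skeleton, each strand independently contains a loop surrounding $B(x,r_{m+1})$ with probability at least $c$, by Harnack's inequality. Suppose that one strand does, and that $x$ is active because of a hop $(u,v)$. The subpaths that start at $u$ and at $v$ both meet this strand before leaving $B(x,r)$. By regularity, $u$ and $v$ are then joined at cost at most $3\tau^s$, contrary to \eqref{eq:nohop}. So no strand contains such a loop, and \eqref{eq:word} follows.

As $m$ is of order $\log(1/\ell)$, we can fix $K$ so that \eqref{eq:word} is at most $C\ell^{10}$ for $j=Km$. Condition on a skeleton with $\sum n_k\le Km$. At least $m/4$ odd indices $k$ satisfy $n_k+n_{k+1}\le4K$. Whether $\rho_k$ is good depends only on the cores in its shell, so these events are conditionally independent. It remains to show that each fails with probability at most $q$, where $q>0$ is a constant so small that $q^{m/4}\le\ell^{10}$.

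Decompose a strand at its first and last times in the shell. Both endpoints of the strand are at distance at least $\rho/4$ from the shell, so the entrance and exit kernels are bounded after scaling. Hence the conditional law of the core has bounded density with respect to a reference law, under which the strand starts uniformly on its sphere and is neither conditioned nor weighted. Up to scaling, there are only finitely many joint reference laws for at most $4K$ strands. So it suffices to make the failure probability arbitrarily small under each of them.

Disjoint cores are compact and thus at positive distance, so (G1) holds with high probability if $\kappa$ is small. The distance from a core to $x$ is almost surely not $\rho$, so (G2) holds with high probability if $\eta$ is small. With $\eta$ fixed, the cores contain finitely many endpoints of visits. Their directions are almost surely distinct, because hitting distributions of spheres have no atoms. So (G3) holds with high probability if $\kappa'$ is small.
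\end{proof}

\subsection{Trading a hop for a toll}
Fix $x$ and $\rho=\rho_k$, and translate $x$ to the origin. The \emph{exterior} is the sequence of pieces of the path left after removing the visits. It stays in $\{|z|\ge(1-\eta)\rho\}$, and it determines the endpoints of the visits. Suppose that these satisfy (G3). To an endpoint with direction $e$ we attach the cone
\[
\{z\neq0:\big|z/|z|-e\big|<\kappa'/2\}.
\]
These cones are disjoint. We say that the visits form a \emph{star} if each has duration at most $\tau$ and consists of a \emph{leg}, a \emph{middle} and a second \emph{leg}, such that:
\begin{itemize}
\item the first leg stays in the cone of the starting point, and the second in the cone of the ending point;
\item each leg has toll at least $h\rho^{2s}$ between $\{|z|\le\rho/3\}$ and $\{|z|\ge\rho/2\}$;
\item each middle stays in $B(0,\rho/3)$ and intersects the middle of the first visit.
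\end{itemize}

\begin{lemma}\label{lem:star}
There are $h,c>0$ such that, given any exterior satisfying (G3) whose initial and final points lie outside $B(0,r)$, the visits form a star with probability at least $c$.
\end{lemma}

\begin{proof}
Scale so that $\rho=1$, and take $\eps$ much smaller than $\eta$ and $\kappa'$. Consider a visit from $(1-\eta)e$ to $e'$, at first without conditioning on its exit point. By Lemma \ref{lem:tube}, with probability bounded below it makes a suitable first leg ending in $B(e/4,\eps)$.

Next, with probability bounded below, it moves inside $B(0,1/3)$ to $B(e'/4,\eps)$ and does the following on its way. If it is the first visit, it draws a path in $B(0,1/8)$ whose capacity (for $d=3$) or diameter (for $d=2$) is bounded below. If it is a later visit, it hits that path. By Lemma \ref{lem:tube} again, with probability bounded below it then travels to $B(3e'/4,\eps)$ inside its second cone, with a toll bounded below.

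At that moment, conditioning on the exit point $e'$ multiplies the law by a ratio of Poisson kernels which is bounded below. From $B(3e'/4,\eps)$, the conditioned motion stays in the part of the cone where $|z|>1/2$ with probability bounded below, since that region agrees with the unit ball near $e'$. By \eqref{eq:prolong}, this last part does not change the toll. As the number of visits is bounded, the lemma follows.
\end{proof}

The next lemma is deterministic, and it is the heart of the proof.

\begin{lemma}\label{lem:surgery}
Let $w$ be a path for which $x$ is active and $\rho$ is good. Let $w'$ be a path with the same exterior whose visits form a star. Then $x$ is charged for $w'$.
\end{lemma}

\begin{proof}
Write $\VV=\VV_{\ell,\lambda}$. Let $J_1,\dots,J_p$ be the closed time intervals of the visits of $w$, and $J'_1,\dots,J'_p$ those of $w'$. All have length at most $\tau$, and so do the strands of $w$. We identify the exterior times of the two paths. For either path, call a step \emph{affected} if it is a ride whose time interval meets a visit, or a switch or hop one of whose two times belongs to a visit. Unaffected steps are allowed in both paths and have the same cost in both.

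\medskip\noindent\emph{Step 1: the star saves a hop.} We show that
\begin{equation}\label{eq:save}
\VV(w')\le\VV(w)-\tfrac{9}{10}\lambda+5\tau^s .
\end{equation}
Take an efficient chain $\gamma$ for $w$ with a hop in $B(0,r_{m+1})$. This hop is affected. Follow $\gamma$ up to its first affected step. If that step is a ride, shorten it so that it stops at the first endpoint of a visit that it meets. Otherwise, stop just before that step. We are then at an exterior time whose position lies in $B(0,\rho+\ell)\subset B(0,(1+\eta)\rho)$. This time belongs to a core, which meets a visit by (G2). One more ride, through the exterior and of length at most $\tau$, takes us to an endpoint of a visit.

Do the same backwards from the end of $\gamma$. The two chains so obtained are allowed in $w'$. Neither contains the hop, so their total cost is at most $\cost(\gamma)-\lambda+2\tau^s$. In $w'$, any two endpoints of visits are joined through the first middle by three rides and two switches, at cost at most $3\tau^s$. This proves \eqref{eq:save}.

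\medskip\noindent\emph{Step 2: a chain that does not pay avoids the centre.} Suppose that $x$ is not charged for $w'$. Then some efficient chain $\gamma'$ for $w'$ spends less than $\lambda\ell^{5\delta}$ on steps with an end in $B(0,r)$. In particular, none of these steps is a hop.

We claim that no step of $\gamma'$ has an end in $B(0,\rho/3)$. Otherwise, follow the curve of $\gamma'$ from that end until it first reaches $\partial B(0,\rho/2)$. All steps involved start in $B(0,r)$. After its last passage in $B(0,\rho/3)$, the curve crosses an annulus in which $w'$ consists only of legs. The legs lie in disjoint cones, so this crossing is drawn by a chain within a single leg. It therefore costs at least $h\rho^{2s}$, which exceeds $\lambda\ell^{5\delta}$ by \eqref{eq:scales}. This is a contradiction.

\medskip\noindent\emph{Step 3: a chain that avoids the centre can be copied in $w$.} Let $\Delta(u,v)$ be the infimum of the costs of chains from $u$ to $v$ in $w$. Let $t_i=\min J_i$. Define a non-decreasing map $\phi$ from the times of $w'$ to those of $w$ by sending $J_i'$ to $t_i$ and using the natural identification elsewhere. Give each affected step $(u,v)$ of $\gamma'$ a label $i$ such that $J'_i$ makes it affected. We claim that
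\begin{equation}\label{eq:copy}
\max\big\{\Delta(\phi u,\phi v),\ \Delta(\phi u,t_i),\ \Delta(t_i,\phi v)\big\}\le\cost(u,v)+C\tau^s .
\end{equation}
There are no affected hops, so three cases remain.
\begin{itemize}
\item The step is a ride. Then $t_i$ lies between $\phi u$ and $\phi v$, and $|\phi u-\phi v|\le|u-v|+p\tau$. The claim follows because $s\le1$.
\item The step is a switch between two times in visits. By Step 2 both times are on legs. The cones are disjoint, so they are on the same leg, and $\phi u=\phi v=t_i$.
\item The step is a switch between a time in $J_i'$ and an exterior time, say $v$. The point $w'(v)$ lies in one of the two cones of this visit and satisfies $(1-\eta)\rho\le|w'(v)|\le\rho$. It is thus within $(\eta+\kappa')\rho<\kappa\rho$ of an endpoint of the visit. In $w$, the time $\phi v$ and the corresponding endpoint of $J_i$ belong to cores. By (G1), these cores coincide or intersect. Hence $\Delta(t_i,\phi v)\le3\tau^s$.
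\end{itemize}
Now follow $\gamma'$ and copy its unaffected steps. On meeting an affected step with label $i$, look at the last step of $\gamma'$ with that label. If it is the same step, use the first bound in \eqref{eq:copy}. If not, go to $t_i$ by the second bound, and from there to the image of the final time of that last step by the third. Each label is treated at most once. Therefore
\[
\VV(w)\le\cost(\gamma')+2pC\tau^s\le\VV(w')+\tfrac1{10}\lambda+2pC\tau^s .
\]
Since $p$ is bounded and $\tau^s=\lambda\ell^{s\delta}$, this contradicts \eqref{eq:save} for small $\ell$.
\end{proof}

\begin{proposition}\label{prop:trade}
Let $E_{x,k}$ be the event that $x$ is active and $\rho_k$ is good. Then
\[
\P(E_{x,k})\le C\ell^{c_0a/2}\,\P(x\text{ is charged}).
\]
\end{proposition}

\begin{proof}
Let $O$ be the event that $E_{x,k}$ has positive conditional probability given the exterior. On $O$, some choice of the visits makes $x$ active and $\rho$ good. Lemmas \ref{lem:star} and \ref{lem:surgery} then give
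\[
\P(x\text{ is charged})\ge c\,\P(O).
\]

On $E_{x,k}$, an efficient chain has a hop with both ends in $B(x,\rho/4)$. By \eqref{eq:nohop}, its two times belong to distinct visits with disjoint ranges. Within each visit, consider the successive passages from $B(x,\rho/4)$ to $\partial B(x,\rho/2)$. Two passages in distinct visits must then form a near miss in the sense of Lemma \ref{lem:miss}, with $\eps=4\ell/\rho$.

Without the conditioning on exit points, the number of passages in a visit has a geometric tail. Up to the end of any given passage, the conditioning has bounded density. On $O$, the number of visits is bounded. Summing the bound of Lemma \ref{lem:miss} over pairs of passages, we get $\P(E_{x,k})\le C(\ell/\rho)^{c_0}\P(O)$. We conclude by \eqref{eq:scales}.
\end{proof}

\subsection{Bootstrapping the price}
Let $v_j$ be the infimum of the total cost of the rides, over chains from $0$ to $T$ with exactly $j$ hops. Then
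\[
\VV_{\ell,\lambda}[0,T]=\min_{j\ge0}\,(v_j+j\lambda).
\]
Let $N_\lambda$ be the smallest minimiser. It satisfies $N_\lambda\le T^s/\lambda$, and some efficient chain has exactly $N_\lambda$ hops. On $[\ell^\beta,1]$ the function $\lambda\mapsto\VV_{\ell,\lambda}[0,T]$ is a minimum of finitely many affine functions, and $N_\lambda$ is its right derivative. We now improve on the obvious bound $\E[\lambda N_\lambda]\le1$.

\begin{proposition}\label{prop:few}
There is $c>0$ such that $\E[\lambda N_\lambda]\le\ell^{c}$ for all small $\ell$ and all $\lambda\in[\ell^\beta,1]$.
\end{proposition}

\begin{proof}
Paths that are not regular contribute less than any power of $\ell$, by Cauchy--Schwarz. For a regular path, $N_\lambda\le\ell^{-3}$ and only the $O(\ell^{-6})$ points of $\mathcal X\cap B(0,2/\ell)$ can be active. By Lemma \ref{lem:good}, the paths for which some active point has no good radius contribute at most $C\ell$. For any other regular path, take an efficient chain with $N_\lambda$ hops.

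Consider first the hops with no end within $2r$ of $W_0$ or $W_T$. Each has both ends in $B(x,r_{m+1})$ for some active $x$, and $E_{x,k}$ holds for some $k$. By \eqref{eq:nohop}, at most one hop starts in each visit at radius $\rho_k$. So each $x$ accounts for a bounded number of hops. By Proposition \ref{prop:trade} and \eqref{eq:budget}, these hops contribute to $\E[\lambda N_\lambda]$ at most
\[
C\lambda\sum_{x,k}\P(E_{x,k})\le Cm\,\ell^{c_0a/2-8\delta}=Cm\,\ell^{c_0a/4}.
\]

Consider next the hops with an end in $B(0,2r)$. Let $Q$ be the number of passages of $W$ from $B(0,3r)$ to $\partial B(0,6r)$ that start before time $T$. By \eqref{eq:nohop} there are at most $Q$ such hops. After each passage, the probability of not returning to $B(0,3r)$ before time $T$ is at least $c/L$, where $L=\log(1/\ell)$. Thus $\E[Q^2]\le CL^2$ and $\P(Q>L^3)\le Ce^{-cL^2}$.

If there is such a hop and $|W_T|>6r$, then all $Q$ passages are completed before $T$, and by \eqref{eq:nohop} two of them form a near miss. By Lemma \ref{lem:miss}, the probability that there is such a hop is at most
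\[
\P(|W_T|\le6r)+Ce^{-cL^2}+CL^6(\ell/r)^{c_0}\le\ell^{c}.
\]
By Cauchy--Schwarz these hops contribute at most $CL\ell^{c/2}$. The hops near $W_T$ satisfy the same bound, by time reversal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:V=D}(ii)]
By Proposition \ref{prop:few},
\[
\E\big[\VV_{\ell,1}[0,T]-\VV_{\ell,\ell^\beta}[0,T]\big]=\int_{\ell^\beta}^1\E[N_\lambda]\,\mathrm d\lambda\le\beta\,\ell^{c}\log(1/\ell).
\]
If $T\le1$, a hop of price $1$ costs at least as much as the single ride from $0$ to $T$. In that case $\VV_{\ell,1}[0,T]=\DD[0,T]$. Hence there is $t\in[1/2,1]$ such that
\[
\E\big[\DD[0,t]-\VV_{\ell,\ell^\beta}[0,t]\big]\le C\ell^{c/2}.
\]
By scaling, $\VV_{\ell,\lambda}[0,t]$ has the law of $t^s\,\VV_{\ell/\sqrt t,\,\lambda/t^s}[0,1]$, which is at most $t^s\,\VV_{\ell,2\lambda}[0,1]$. This proves the claim with the price $2\ell^\beta$ in place of $\ell^\beta$. Applying it with a slightly larger $\beta$ removes the factor $2$.
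\end{proof}

\section{Properties of the exponent}

We finish by showing that $1/\theta$ is the dimension of the infinite trace in $\Z^3$, and by identifying \eqref{eq:theta} with the exponent of \cite{BH,Shiraishi}.

\subsection{Dimension of the infinite trace}
By Theorem \ref{thm:V=D}, the walk has tolls of its own. Transience then makes many of them permanent. We use two theorems of Dvoretzky and Erd\H{o}s \cite{DE}: almost surely $|S_n|=n^{1/2+o(1)}$, and the number of points in $S[0,n]$ is asymptotic to a positive multiple of $n$.

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Proposition \ref{prop:upper} and Borel--Cantelli give $\Gamma(n)\le n^{\theta+o(1)}$ almost surely.

For the lower bound, fix $\alpha<\beta<2s<2\theta$. Restrict the event of Lemma \ref{lem:slab} so that $W$ is bounded by a constant and $Y_1>y'+2b$, for some $b>0$. On this event $\VV_{\ell_n,\ell_n^\beta}[0,1]\ge5h/2$, except with probability $o(1)$. We combine this with \eqref{eq:kmt}, Proposition \ref{prop:lower} and the rotation invariance of $W$. For all large $n$ and every unit vector $e$, the following then has probability at least $c$. The walk $S[0,n]$ stays in $B(0,C\sqrt n)$, it ends in $\{\langle z,e\rangle\ge(y'+3b/2)\sqrt{n/3}\}$, and every path in $\G_n$ from $\{\langle z,e\rangle\le0\}$ to $\{\langle z,e\rangle\ge(y'+b)\sqrt{n/3}\}$ has at least $n^{\alpha/2}$ edges.

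Let $\sigma_k$ be the exit time of $S$ from $B(0,4^k)$. Call $k$ \emph{successful} if:
\begin{itemize}
\item every path in the trace of $S[\sigma_k,\sigma_{k+1}]$ from $B(0,2\cdot4^k)$ to the complement of $B(0,3\cdot4^k)$ has at least $c4^{k\alpha}$ edges;
\item the walk never returns to $B(0,3\cdot4^k)$ after $\sigma_{k+1}$.
\end{itemize}
For large $k$, success has probability at least $c$ given $S[0,\sigma_k]$. Indeed, we can repeat the three stages in the proof of Lemma \ref{lem:tube}. The invariance principle handles the first and third, and the previous paragraph handles the second, with $n$ a small multiple of $16^k$. Transience gives the last requirement. If $k$ is successful, every vertex outside $B(0,3\cdot4^k)$ is at distance at least $c4^{k\alpha}$ from the origin in $\G_\infty$.

A failure at $k$ is revealed at a stopping time. It is revealed after $\sigma_{k+i}$ with conditional probability at most $C4^{-i}$, since this requires a return from distance $4^{k+i}$. After each failure, try again at the first scale not yet reached. The number of attempts has a geometric tail, and so does the number of scales used by each failure. Hence $[k,k+i]$ contains no successful index with probability at most $Ce^{-ci}$. By Borel--Cantelli, $[k,k+\sqrt k]$ contains one for all large $k$.

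Since $|S_n|=n^{1/2+o(1)}$, we get $\dist_\infty(S_0,S_n)\ge n^{\alpha/2+o(1)}$. Letting $\alpha\uparrow2\theta$ proves the first assertion. For each $\eps>0$ and all large $R$, the ball of radius $R$ therefore contains $S[0,R^{1/\theta-\eps}]$ and is contained in $S[0,R^{1/\theta+\eps}]$. This proves the second.
\end{proof}

\subsection{The block exponent}\label{sec:block}
Let $b_n$ be the number of vertices on a shortest path from $[0,1]$ to $[n-1,n]$ in the block graph of $W|_{[0,n]}$, with $b_0=0$. Such a path gives a chain with one ride in each block, so $b_n\ge\DD[0,n]$. Hence $\E[b_n]\ge cn^s$ for every $s<\theta$.

Conversely, the proof of Proposition \ref{prop:upper} applies to $\max_{k\le n}b_k$. The quantity $b_k$ increases by at most one at each step and is subadditive under concatenation, and disjoint time intervals are independent. This gives \eqref{eq:nbu}. In place of \eqref{eq:Hn} we use the Brownian chains themselves, enlarging each ride to a non-degenerate interval with integer endpoints. A switch then joins two blocks that are equal or adjacent, so no approximation is needed. We obtain $\E[b_n]\le Cn^{s'}$ for every $s'>\theta$.

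Thus $\E[b_n]=n^{\theta+o(1)}$, and $\theta$ is the block exponent. In particular $\theta<1$ by \cite[Theorem 1.2]{BH}. This completes the proof of Theorem \ref{thm:main}.

\end{document}
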